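\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\wti}{\widetilde}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\jap}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\am}{am}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Ovals Conjecture]{Sharp Eigenvalue Bounds for Schr\"odinger
Operators on Closed Curves: A Proof of the Ovals Conjecture}
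\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ovals conjecture, ground states, periodic Schr\"odinger operators,
Lieb--Thirring bounds}
\subjclass[2020]{34L15, 53A04, 81Q10}

\begin{abstract} We prove the conjecture of Benguria and Loss that
$-d^2/ds^2+\kappa^2\geq 1$ on every closed curve of length $2\pi$ with
curvature $\kappa$, and we find all cases of equality. A sharp Lieb--Thirring
bound for the two lowest Floquet eigenvalues of a periodic Schr\"odinger
operator follows.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $\Gamma$ be a closed curve of length $2\pi$ in $\bbR^\nu$, $\nu\geq 2$,
parametrized by arclength $s\in\bbT=\bbR/2\pi\bbZ$. Its tangent, $T=\Gamma'$,
obeys
\begin{equation} \label{1.1}
\abs{T(s)}=1, \qquad \int_\bbT T(s)\, ds=0.
\end{equation}
Our only regularity assumption is $T\in H^1(\bbT;\bbR^\nu)$, so the curvature,
$\kappa=\abs{T'}$, is in $L^2$. Self-intersections are allowed. We will study
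\begin{equation} \label{1.2}
H_\Gamma=-\frac{d^2}{ds^2}+\kappa(s)^2,
\end{equation}
defined on $L^2(\bbT)$ by its quadratic form on $H^1(\bbT)$. Its eigenvalues
are denoted $E_1(\Gamma)<E_2(\Gamma)\leq\cdots$. The ground state is
continuous and strictly positive.

Call $\Gamma$ a {\it Benguria--Loss oval\/} if
\begin{equation} \label{1.3}
T=\frac{X_0}{\abs{X_0}}, \qquad X_0(s)=p\cos s+q\sin s,
\end{equation}
for some linearly independent $p,q\in\bbR^\nu$. These curves interpolate
between the circle and, in the limit, a doubly covered segment. The tangential
component of the equation $X_0''=-X_0$ reads $H_\Gamma\abs{X_0}=\abs{X_0}$, so
they all have $E_1=1$. Benguria and Loss \cite{BL} conjectured in 2004 that no
closed plane curve has a lower eigenvalue. We will prove this, in any
dimension:

\begin{theorem}\label{T1.1} For every closed curve of length $2\pi$ in
$\bbR^\nu$,
\begin{equation} \label{1.4}
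E_1(\Gamma)\geq 1.
\end{equation}
Equality holds if and only if $\Gamma$ is a Benguria--Loss oval.
\end{theorem}

The lower bound $\frac12$ is in \cite{BL}, and Linde \cite{Lin} raised it to
$0.60$. Burchard and Thomas \cite{BT} proved that the ovals are local
minimizers. Denzler \cite{Den} proved that minimizers exist and are convex
plane curves, and Bernstein and Mettler \cite{BM} explained the symmetry behind
\eqref{1.3}. The best earlier bound known to us, about $0.96$, is due to
Suragan \cite{Sur}.

For $X,Y\in H^1(\bbT;\bbR^\nu)$, put
\begin{equation} \label{1.5}
Q(X,Y)=\int_\bbT (X'\cdot Y'-X\cdot Y)\, ds, \qquad Q(X)=Q(X,X).
\end{equation}
Since $T\cdot T'=0$, any real $f\in H^1(\bbT)$ has
\begin{equation} \label{1.6}
\jap{f,(H_\Gamma-1)f}=Q(fT).
\end{equation}
Taking $f=\abs{X}$ and $T=X/\abs{X}$ gives the form of the problem used in
\cite{BT}. It is Wirtinger's inequality with the mean replaced by the geometric
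median:

\begin{corollary}\label{C1.2} If $X\in H^1(\bbT;\bbR^\nu)$ has no zeros and
$\int_\bbT X/\abs{X}\, ds=0$, then
\begin{equation} \label{1.7}
\int_\bbT \abs{X'}^2\, ds\geq\int_\bbT \abs{X}^2\, ds,
\end{equation}
with equality exactly when $X=p\cos s+q\sin s$.
\end{corollary}

Next, let $E_1(\Gamma;\lambda)$ be the lowest eigenvalue of
$-d^2/ds^2+\lambda\kappa^2$. Exner, Harrell, and Loss \cite{EHL} showed that
the circle minimizes it for $0<\lambda\leq\frac14$ and does not for
$\lambda>1$. Theorem~\ref{T1.1} settles the range in between:

\begin{corollary}\label{C1.3} For every $\lambda>0$,
\begin{equation} \label{1.8}
\inf_\Gamma E_1(\Gamma;\lambda)=\min(\lambda,1).
\end{equation}
The circle is the only minimizer if $\lambda<1$, and there is no minimizer if
$\lambda>1$.
\end{corollary}

Indeed, for $\lambda<1$, the operator is
$\lambda H_\Gamma+(1-\lambda)(-d^2/ds^2)\geq\lambda$, and equality requires an
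oval with $\abs{X_0}$ constant. For $\lambda>1$, positivity of the ground state
gives $E_1(\Gamma;\lambda)>E_1(\Gamma)\geq 1$, and Example~\ref{E1.5} below
shows that the infimum is $1$.

Benguria and Loss were led to \eqref{1.4} by the Lieb--Thirring conjecture
\cite{LT} that the negative eigenvalues, $e_j$, of $-d^2/dx^2+V$ on $L^2(\bbR)$
obey
\begin{equation} \label{1.9}
\sum_j\, \abs{e_j}\leq\frac{4}{3\sqrt3\,\pi}\int_\bbR V_-(x)^{3/2}\, dx,
\end{equation}
where $V_-=\max(-V,0)$. Read and Schulz \cite{RS} recently proved \eqref{1.9};
see \cite{OAI} for other powers. The whole line corresponds only to the
degenerate case of \eqref{1.7} in which $X$ reaches the origin. The full
inequality is a statement about periodic potentials.

Let $V\in L^{3/2}_{\mathrm{loc}}(\bbR)$ be real with period $\ell$. Let
$\varepsilon_1(\alpha)\leq\varepsilon_2(\alpha)$ be the two lowest eigenvalues
of $-d^2/dx^2+V$ under the Floquet condition $w(x+\ell)=e^{i\alpha}w(x)$.

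\begin{theorem}\label{T1.4} For every real $\alpha$,
\begin{equation} \label{1.10}
\varepsilon_1(\alpha)+\varepsilon_2(\alpha)\geq
-\frac{4}{3\sqrt3\,\pi}\int_0^\ell V_-(x)^{3/2}\, dx.
\end{equation}
For $\alpha=\pi$, equality holds if and only if
\begin{equation} \label{1.11}
V(x)=-\frac{12K^2}{\ell^2}\, \dn^2\biggl(\frac{4K(x-x_0)}{\ell},k\biggr)
\end{equation}
for some $x_0\in\bbR$ and $0\leq k<1$. Here $\dn$ is the Jacobi elliptic
function of modulus $k$, and $K=K(k)$ is the complete elliptic integral of the
first kind.
\end{theorem}

For $\alpha=\pi$, the two eigenvalues are the edges of the first gap. Applying
\eqref{1.9} to long stretches of $V$ gives \eqref{1.10} only after averaging
over $\alpha$.

\begin{example}\label{E1.5} Let $\Gamma$ be the stadium made of two segments of
length $\pi(1-r)$ and two semicircles of radius $r$. A half sine wave supported
on one segment shows that $E_1(\Gamma;\lambda)\leq(1-r)^{-2}$ for all
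$\lambda$.
\qed
\end{example}

\begin{example}\label{E1.6} For $k=0$, \eqref{1.11} is the constant
$-3\pi^2/\ell^2$, and both sides of \eqref{1.10} equal $-4\pi^2/\ell^2$ at
$\alpha=\pi$. The average of the left side over $\alpha$ is
$-10\pi^2/(3\ell^2)$, so the averaged bound does not see this case of equality.
\qed
\end{example}

Our strategy resembles the comparison argument of Frank, Simon, and Weidl
\cite{FSW}, which they trace to the Birman school \cite{BLS}. They write trial
functions as $gu_0$, with $u_0$ a positive ground state, and then exchange the
positive factor while keeping $g$. This carries a negative subspace of a model
problem to a negative subspace of the same dimension for the problem at hand,
and the min-max principle does the rest.

Here the model is the circle, and there are two differences. First, negative
subspaces ordinarily give upper bounds on eigenvalues. To get a lower bound, we
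use that $Q$ has exactly two negative directions when $\nu=2$, and we place
both of them in the $Q$-orthogonal complement of the fields $fT$. Second, the
positive factor is obtained from a Riemann--Hilbert problem rather than from a
differential equation. It is explicit, and on the Benguria--Loss ovals it is
the ground state of $H_\Gamma$. Finding this factor is the main new step.

We construct the factor in Section~\ref{s2} and prove Theorem~\ref{T1.1} for
convex curves in Section~\ref{s3}. Section~\ref{s4} compares a general curve
with a convex one, and Section~\ref{s5} has the proof of Theorem~\ref{T1.4}.
Section~\ref{s6} treats curves that fail to close. Throughout,
$\hat h_n=\frac{1}{2\pi}\int_0^{2\pi}h(t)e^{-int}\, dt$.

\section{A Substitute Ground State for Convex Curves} \label{s2}

In this section and the next, $\Gamma$ is a convex plane curve. After an
orthogonal change of coordinates, this means
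\begin{equation} \label{2.1}
T(s)=(\cos\vartheta(s),\sin\vartheta(s)), \qquad
\vartheta(0)=0, \quad \vartheta(2\pi)=2\pi,
\end{equation}
with $\vartheta\in H^1(0,2\pi)$ and $\vartheta'=\kappa\geq 0$. We allow $\kappa$
to vanish. Arclength, as a function of the tangent angle $\theta\in(0,2\pi)$,
is
\begin{equation} \label{2.2}
\sigma(\theta)=\abs{\{s\in[0,2\pi]:\vartheta(s)<\theta\}}.
\end{equation}
Note that $\sigma(\vartheta(s))=s$ whenever $\vartheta'(s)>0$.

Let $\mu$ be the image of the measure $ds/\pi$ under $\vartheta$, viewed as a
measure on $\bbT$. It has total mass $2$. Since $\vartheta$ is continuous and
onto, every open arc has positive measure. Therefore the moments
$c_n=\frac12\int e^{-in\varphi}\, d\mu(\varphi)$ obey
\begin{equation} \label{2.3}
c_1=0, \qquad \abs{c_2}<1,
\end{equation}
where the first relation is \eqref{1.1}. Our positive factor is
\begin{equation} \label{2.4}
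u_0(\theta)=\exp\biggl(-\int\log\abs{e^{i\theta}-e^{i\varphi}}\,
d\mu(\varphi)\biggr).
\end{equation}
It will multiply the real functions
\begin{equation} \label{2.5}
g_a(\theta)=ae^{-i\theta}+\bar ae^{i\theta}, \qquad a\in\bbC.
\end{equation}

For the circle, $\sigma(\theta)=\theta$ and $u_0=1$, so
$g_au_0e^{i\sigma}=a+\bar ae^{2i\theta}$. This has no negative frequencies and
no frequency $1$. The purpose of $u_0$ is to keep these two properties for
every $\Gamma$:

\begin{theorem}\label{T2.1} For each $a\in\bbC$, the function
$z=g_au_0e^{i\sigma}$ is in $L^1(0,2\pi)$ and obeys
\begin{gather}
\hat z_n=0 \quad\text{for $n<0$ and for $n=1$}, \label{2.6} \\
\abs{\hat z_2}\geq(1-\abs{c_2})\abs{a}. \label{2.7}
\end{gather}
\end{theorem}

\begin{remark} The function $F$ in the proof is classical. It is the
Schwarz--Christoffel expression for the derivative of a conformal map onto a
convex domain (see \cite{Dur}). Multiplying it by a polynomial is the standard
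way to produce analytic functions whose boundary argument is prescribed modulo
$\pi$ (see \cite{Gak}). What we exploit is that $\Gamma$ closes exactly when
$F'(0)=0$.
\end{remark}

\begin{lemma}\label{L2.2} $u_0\in L^1(0,2\pi)$.
\end{lemma}

\begin{proof} Every atom of $\mu$ has mass less than $1$. For if
$\mu(\{\varphi_0\})\geq 1$, then
$\int\cos(\varphi-\varphi_0)\, d\mu(\varphi)=0$ forces all the remaining mass
to sit at $\varphi_0+\pi$, and some open arc has measure zero.

Thus any given point lies in an open arc, $I$, with $0<m=\mu(I)<1$. For
$\theta$ near that point, the complement of $I$ contributes a bounded factor to
\eqref{2.4}. By Jensen's inequality,
\[
u_0(\theta)\leq C\int_I\, \abs{e^{i\theta}-e^{i\varphi}}^{-m}\,
\frac{d\mu(\varphi)}{m}
\]
for such $\theta$. The right side is integrable in $\theta$ because $m<1$. The
lemma follows by compactness of $\bbT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2.1}] For $\abs{\zeta}<1$, use the
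principal logarithm to define
\begin{equation} \label{2.8}
F(\zeta)=\exp\biggl(-\int\log(1-\zeta e^{-i\varphi})\, d\mu(\varphi)\biggr)
=\exp\biggl(\,\sum_{n=1}^\infty\frac{2c_n}{n}\,\zeta^n\biggr).
\end{equation}
By \eqref{2.3}, $F(\zeta)=1+c_2\zeta^2+O(\zeta^3)$.

We compute the boundary values. Fix $\theta\in(0,2\pi)$ with
$u_0(\theta)<\infty$; in particular, $\theta$ is not an atom of $\mu$. For
$0<r<1$,
\begin{equation} \label{2.9}
\sqrt r\,\abs{1-e^{it}}\leq\abs{1-re^{it}}\leq 2, \qquad
\abs{\arg(1-re^{it})}\leq\frac{\pi}{2}.
\end{equation}
So we can set $\zeta=re^{i\theta}$ and take $r\uparrow 1$ under the integral in
\eqref{2.8}. The limit, $F(e^{i\theta})$, has modulus $u_0(\theta)$. Since
$\arg(1-e^{it})=\frac12(t-\pi\sgn t)$ for $0<\abs{t}<2\pi$, its argument is
\[
-\frac{1}{2\pi}\int_0^{2\pi}
\bigl[\theta-\vartheta(s)-\pi\sgn(\theta-\vartheta(s))\bigr]\, ds
=\sigma(\theta)-\theta+\delta,
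\]
where $\delta=\frac{1}{2\pi}\int_0^{2\pi}\vartheta\, ds-\pi$ does not depend on
$\theta$. Hence, almost everywhere,
\begin{equation} \label{2.10}
e^{i\delta}z(\theta)=(a+\bar ae^{2i\theta})F(e^{i\theta}).
\end{equation}

By \eqref{2.9}, we also have $\abs{F(re^{i\theta})}\leq r^{-1}u_0(\theta)$. By
the lemma and dominated convergence, $F(re^{i\theta})\to F(e^{i\theta})$ in
$L^1$. So the numbers $e^{i\delta}\hat z_n$ vanish for $n<0$, and for $n\geq 0$
they are the Taylor coefficients of
\[
(a+\bar a\zeta^2)F(\zeta)=a+(\bar a+c_2a)\zeta^2+O(\zeta^3).
\]
This gives \eqref{2.6} and \eqref{2.7}.
\end{proof}

\begin{example}\label{E2.3} Identify $\bbR^2$ with $\bbC$ and take the oval
with $X_0=e^{is}+\tau e^{-is}$, $0\leq\tau<1$. Then
$\vartheta'=(1-\tau^2)/\abs{X_0}^2$ and
$\abs{X_0}\,\abs{1-\tau e^{2i\vartheta}}=1-\tau^2$. So $\sigma'$ is the Poisson
kernel $(1-\tau^2)/\abs{1-\tau e^{2i\theta}}^2$, and
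$F(\zeta)=(1-\tau\zeta^2)^{-1}$. Thus
$u_0\circ\vartheta=\abs{X_0}/(1-\tau^2)$ is the ground state of $H_\Gamma$.
\qed
\end{example}

\section{A Representation for Convex Curves} \label{s3}

The ground state representation displays a Schr\"odinger form as a sum of
squares. We now use $u_0$ to do the same for $H_\Gamma-1$. Recall that
\begin{equation} \label{3.1}
Q(X)=2\pi\sum_{n\in\bbZ}\,(n^2-1)\abs{\hat X_n}^2.
\end{equation}
In particular, if $X$ has mean zero, then $Q(X)\geq 0$, with equality only for
$X=p\cos s+q\sin s$.

\begin{theorem}\label{T3.1} Let $\Gamma$ be a convex plane curve. There is a
real-linear map $a\mapsto Y_a$ from $\bbC$ to $H^1(\bbT;\bbR^2)$ with the
following property. For every real $f\in H^1(\bbT)$, there is a unique $a$ for
which $fT-Y_a$ has mean zero, and then
\begin{equation} \label{3.2}
\jap{f,(H_\Gamma-1)f}=Q(fT-Y_a)
+2\pi\sum_{n=2}^\infty\frac{n}{n^2-1}\,\abs{\hat z_n}^2,
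\end{equation}
where $z=g_au_0e^{i\sigma}$. Consequently, $\jap{f,(H_\Gamma-1)f}\geq 0$, and
equality implies $fT=p\cos s+q\sin s$ for some $p,q\in\bbR^2$.
\end{theorem}

The next lemma turns a function of $\theta$ into a field that is $Q$-orthogonal
to every $fT$, and it computes the energy of that field.

\begin{lemma}\label{L3.2} Let $A\in L^1(0,2\pi)$ be real, and suppose
$z=Ae^{i\sigma}$ obeys \eqref{2.6}. Then there is $Y\in H^1(\bbT;\bbR^2)$,
depending linearly on $A$, with
\begin{gather}
Q(Y,fT)=0 \quad\text{for all real $f\in H^1(\bbT)$}, \label{3.3} \\
Q(Y)=-2\pi\sum_{n=2}^\infty\frac{n}{n^2-1}\,\abs{\hat z_n}^2. \label{3.4}
\end{gather}
\end{lemma}

\begin{proof} We extend the dot product bilinearly to $\bbC^2$. The unit normal
at tangent angle $\theta$ is
\[
N(\theta)=(-\sin\theta,\cos\theta)=e^{i\theta}v+e^{-i\theta}\bar v,
\qquad v=\tfrac12(i,1).
\]
So $zN$ has Fourier coefficients $b_m=\hat z_{m-1}v+\hat z_{m+1}\bar v$. Since
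$v\cdot v=0$ and $\abs{v}^2=\frac12$,
\begin{equation} \label{3.5}
\abs{b_m}^2=\tfrac12\bigl(\abs{\hat z_{m-1}}^2+\abs{\hat z_{m+1}}^2\bigr).
\end{equation}
By \eqref{2.6}, $b_m=0$ for $m=0$ and for $m\leq-2$. Because $b_0=0$, the
functions
\begin{equation} \label{3.6}
Z(\theta)=\int_0^\theta z(\varphi)N(\varphi)\, d\varphi, \qquad
W(s)=Z(\vartheta(s))
\end{equation}
are continuous on $\bbT$.

Since $\vartheta$ is monotone and absolutely continuous, we may substitute
$\varphi=\vartheta(s)$ in \eqref{3.6}. This shows that $W$ is absolutely
continuous, with
\begin{equation} \label{3.7}
W'(s)=e^{is}\psi(s), \qquad
\psi(s)=\kappa(s)A(\vartheta(s))N(\vartheta(s)),
\end{equation}
where $\psi=0$ if $\kappa=0$. Here we used $\sigma(\vartheta(s))=s$ for
$\kappa(s)>0$. The field $\psi$ is real and integrable, and $\psi\cdot T=0$.

Define real fields $P,Y$ on $\bbT$ by $e^{-is}W=P-iY$. By \eqref{3.7},
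$P'-iY'=-iP-Y+\psi$. Thus $Y'=P$ is absolutely continuous on $\bbT$, and
\begin{equation} \label{3.8}
Y''+Y=\psi.
\end{equation}
Integrating by parts, $Q(Y,X)=-\int_\bbT\psi\cdot X\, ds$ for all
$X\in H^1(\bbT;\bbR^2)$. The choice $X=fT$ proves \eqref{3.3}. The choice $X=Y$
gives
\begin{equation} \label{3.9}
Q(Y)=\Ima\int_0^{2\pi}\overline{W'}\cdot W\, ds
=\Ima\int_0^{2\pi}\overline{Z'}\cdot Z\, d\theta.
\end{equation}

Now $Z'=zN$ is in $L^1$, and $\hat Z_m=b_m/(im)$ for $m\neq 0$. The Abel means
of the Fourier series of $Z$ converge to $Z$ uniformly. Hence
\begin{equation} \label{3.10}
Q(Y)=-2\pi\lim_{r\uparrow 1}\sum_{m\neq 0}r^{\abs{m}}\,\frac{\abs{b_m}^2}{m}
=-2\pi\sum_{m\neq 0}\frac{\abs{b_m}^2}{m}.
\end{equation}
The last step is monotone convergence, since only the term $m=-1$ can be
negative. By \eqref{3.5} and \eqref{2.6},
\[
\sum_{m\neq 0}\frac{\abs{b_m}^2}{m}
=\frac12\sum_{n\geq 0,\ n\neq 1}
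\biggl(\frac{1}{n+1}+\frac{1}{n-1}\biggr)\abs{\hat z_n}^2.
\]
The term $n=0$ vanishes, and the others give \eqref{3.4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3.1}] By Theorem~\ref{T2.1}, the lemma
applies to $A=g_au_0$. Let $Y_a$ be the resulting field. By \eqref{3.4} and
\eqref{2.7},
\begin{equation} \label{3.11}
Q(Y_a)\leq-\frac{4\pi}{3}\,(1-\abs{c_2})^2\abs{a}^2,
\end{equation}
which is negative for $a\neq 0$. By \eqref{3.1}, $Y_a$ then has nonzero mean.
So the real-linear map $a\mapsto\int_\bbT Y_a\, ds$ from $\bbC$ to $\bbR^2$ is
one-to-one, and hence onto. This gives existence and uniqueness of $a$.

By \eqref{3.3},
\[
Q(fT-Y_a)=Q(fT)+Q(Y_a),
\]
which is \eqref{3.2}, in view of \eqref{1.6} and \eqref{3.4}. Both terms on the
right of \eqref{3.2} are nonnegative. If both vanish, then $a=0$ by
\eqref{2.7}. So $fT$ has mean zero and $Q(fT)=0$, and the last claim follows
from \eqref{3.1}.
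\end{proof}

\begin{remark} As a check on the constants, take the circle and $a=1$. Then
$z=1+e^{2i\theta}$ and $\psi=(-\sin 2s,1+\cos 2s)$. Up to first harmonics,
$Y_1=(\frac13\sin 2s,1-\frac13\cos 2s)$. Both \eqref{3.1} and \eqref{3.4} give
$Q(Y_1)=-4\pi/3$.
\end{remark}

\section{Comparison for General Curves} \label{s4}

One could now get \eqref{1.4} from Denzler's description of the minimizers
\cite{Den}. We use a direct comparison instead, which needs no existence theory
and applies to all eigenvalues.

\begin{theorem}\label{T4.1} For every closed curve $\Gamma$ as in
Section~\ref{s1}, there is a convex plane curve, $\wti\Gamma$, of length $2\pi$,
with tangent $\wti T\in H^1$ and curvature $\wti\kappa\leq\kappa$ almost
everywhere. In particular, for all $j$,
\begin{equation} \label{4.1}
E_j(\wti\Gamma)\leq E_j(\Gamma).
\end{equation}
\end{theorem}

We quote the Euclidean case of Reshetnyak's majorization theorem \cite{Res};
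see also Sallee \cite{Sal}. It was used in a similar way for knot energies in
\cite{ACFGH}.

\begin{lemma}[\cite{Res}]\label{L4.2} Let $\Gamma$ be a closed rectifiable
curve in $\bbR^\nu$, parametrized by arclength. There is a compact convex set
in $\bbR^2$ whose boundary has the same length as $\Gamma$ and has an arclength
parametrization, $\wti\Gamma$, with
\begin{equation} \label{4.2}
\abs{\Gamma(s)-\Gamma(t)}\leq\abs{\wti\Gamma(s)-\wti\Gamma(t)}
\quad\text{for all $s,t$}.
\end{equation}
If the set is a segment, its boundary is understood to be that segment
traversed back and forth.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T4.1}] Take $\wti\Gamma$ from the lemma. At
first, $\wti T=\wti\Gamma'$ is only a measurable unit vector field. For $h>0$,
let
\begin{align}
D_h(s)&=\frac{12}{h^2}\biggl(1-\frac{\abs{\Gamma(s+h)-\Gamma(s)}^2}{h^2}\biggr)
\notag \\
&=\frac{6}{h^4}\int_s^{s+h}\!\!\int_s^{s+h}\abs{T(t)-T(t')}^2\, dt\, dt',
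\label{4.3}
\end{align}
and define $\wti D_h$ in the same way from $\wti\Gamma$. By \eqref{4.2},
$\wti D_h\leq D_h$. By Parseval's identity,
\[
\int_\bbT D_h\, ds=2\pi\sum_{n\neq 0}\omega_h(n)\abs{\hat T_n}^2, \qquad
\omega_h(n)=\frac{12}{h^2}\biggl(1-\frac{\sin^2(nh/2)}{(nh/2)^2}\biggr),
\]
and likewise for $\wti D_h$. We have $0\leq\omega_h(n)\leq n^2$, and
$\omega_h(n)\to n^2$ as $h\downarrow 0$. So Fatou's lemma gives
$\wti T\in H^1$.

In particular, $\wti T$ is continuous, so the convex set is not a segment. Its
tangent angle is thus monotone, lies in $H^1$, and changes by $2\pi$, as
required in \eqref{2.1}. At any point where both $T$ and $\wti T$ are
differentiable, \eqref{4.3} shows that $D_h\to\kappa^2$ and
$\wti D_h\to\wti\kappa^2$. Hence $\wti\kappa\leq\kappa$ almost everywhere, and
\eqref{4.1} follows from the min-max principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}] Theorems~\ref{T3.1} and \ref{T4.1}
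give \eqref{1.4}, and we saw in Section~\ref{s1} that the ovals have $E_1=1$.

Conversely, suppose $E_1(\Gamma)=1$, and let $f>0$ be the ground state. Then
\[
0=\jap{f,(H_{\wti\Gamma}-1)f}+\int_\bbT(\kappa^2-\wti\kappa^2)f^2\, ds,
\]
and both terms are nonnegative. So $\kappa=\wti\kappa$, and by
Theorem~\ref{T3.1}, $f\wti T$ is a first harmonic. It follows that $f$ and
$\kappa$ have period $\pi$. Since $\int_\bbT\wti\kappa\, ds=2\pi$,
\begin{equation} \label{4.4}
\int_s^{s+\pi}\kappa(t)\, dt=\pi \quad\text{for all $s$}.
\end{equation}

We finish as in Horn's proof of Fenchel's theorem \cite{Horn}. Fix $s$ and put
$y=T(s)+T(s+\pi)$. By \eqref{4.4}, the spherical distances from any $T(t)$ to
$T(s)$ and to $T(s+\pi)$ add up to at most $\pi$. So their cosines have a
nonnegative sum, that is, $y\cdot T(t)\geq 0$. By \eqref{1.1}, $y\cdot T$
vanishes identically. Adding its values at $s$ and $s+\pi$ gives $y=0$.

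Thus $fT$ changes sign under $s\mapsto s+\pi$, so it has mean zero. Since
$Q(fT)=0$, \eqref{3.1} gives $fT=p\cos s+q\sin s$. The vectors $p,q$ are
independent because $f$ has no zeros.
\end{proof}

\section{Periodic Schr\"odinger Operators} \label{s5}

We pass from two eigenfunctions to a curve by the change of variables of
\cite{BL}, using the Hopf map to allow complex functions. Fix $\alpha$, and let
$w_1,w_2$ be eigenfunctions for $\varepsilon_1(\alpha),\varepsilon_2(\alpha)$
that are orthonormal in $L^2(0,\ell)$. They are $C^1$. Write $w=(w_1,w_2)$ and
$\rho=\abs{w_1}^2+\abs{w_2}^2$.

\begin{lemma}\label{L5.1} $\rho$ has no zeros.
\end{lemma}

\begin{proof} If $\rho(x_1)=0$, then $w_1,w_2$ are orthogonal Dirichlet
eigenfunctions on $(x_1,x_1+\ell)$. By min-max, the $j$th Dirichlet eigenvalue
is at least $\varepsilon_j(\alpha)$. So $w_1$ and $w_2$ must be the first and
second Dirichlet eigenfunctions. By Sturm's oscillation theorem,
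$w_j'(x_1+\ell)/w_j'(x_1)$ is negative for $j=1$ and positive for $j=2$. But
both ratios equal $e^{i\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.4}] The $\bbR^3$-valued function
\begin{equation} \label{5.1}
\xi=\bigl(\abs{w_1}^2-\abs{w_2}^2,\ 2\Real(\bar w_1w_2),\
2\Ima(\bar w_1w_2)\bigr)
\end{equation}
has period $\ell$, and $\int_0^\ell\xi\, dx=0$ by orthonormality. Moreover,
\begin{equation} \label{5.2}
\abs{\xi}=\rho, \qquad
\abs{\xi'}^2=4\rho\abs{w'}^2-4(\Ima\bar w\cdot w')^2\leq 4\rho\abs{w'}^2.
\end{equation}
By the lemma, $s=\pi\int_0^x\rho$ is a diffeomorphism of $[0,\ell]$ onto
$[0,2\pi]$. Put $X(s)=\xi(x)$. Then
$\int_\bbT X/\abs{X}\, ds=\pi\int_0^\ell\xi\, dx=0$. By Corollary~\ref{C1.2}
and \eqref{5.2},
\begin{equation} \label{5.3}
\pi\int_0^\ell\rho^3\, dx=\int_\bbT\abs{X}^2\, ds\leq\int_\bbT\abs{X'}^2\, ds
\leq\frac{4}{\pi}\int_0^\ell\abs{w'}^2\, dx.
\end{equation}
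Therefore
\begin{align}
\varepsilon_1(\alpha)+\varepsilon_2(\alpha)
&=\int_0^\ell(\abs{w'}^2+V\rho)\, dx \notag \\
&\geq\int_0^\ell\Bigl(\frac{\pi^2}{4}\,\rho^3+V\rho\Bigr)\, dx
\geq-\frac{4}{3\sqrt3\,\pi}\int_0^\ell V_-^{3/2}\, dx, \label{5.4}
\end{align}
where the last step is pointwise minimization over $\rho\geq 0$. This is
\eqref{1.10}.

If equality holds, then $V=-\frac{3\pi^2}{4}\rho^2$ and $X=p\cos s+q\sin s$. So
$\rho^2=b^2(1-k^2\sin^2(s-s_0))$ for some $b>0$, $0\leq k<1$, and $s_0$. Solving
$ds/dx=\pi\rho$ gives $s-s_0=\am(\pi b(x-x_0),k)$, with $\am$ the Jacobi
amplitude, and so $\rho=b\dn(\pi b(x-x_0),k)$. As $s$ increases by $2\pi$ over
a period, $\pi b\ell=4K$. This yields \eqref{1.11}.

Conversely, given \eqref{1.11}, let $b=4K/(\pi\ell)$ and
$s=\am(\pi b(x-x_0),k)$. Define real functions $w_1,w_2$ by taking $w_1+iw_2$
to be a continuous square root of $X=b(\cos s+i\sqrt{1-k^2}\,\sin s)$. Since
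$X$ winds once around the origin per period, $w_1$ and $w_2$ are antiperiodic.
We have $\rho=\abs{X}$ and $ds=\pi\rho\, dx$, so
\[
\int_0^\ell\rho\, dx=2, \qquad
\int_0^\ell(w_1+iw_2)^2\, dx=\frac1\pi\int_\bbT\frac{X}{\abs{X}}\, ds=0.
\]
Thus the pair is orthonormal. For this pair, the inequalities in \eqref{5.3}
and \eqref{5.4} are all equalities, so $\int_0^\ell(\abs{w'}^2+V\rho)\, dx$
equals the right side of \eqref{1.10}. By the variational principle,
$\varepsilon_1(\pi)+\varepsilon_2(\pi)$ is no larger, so equality holds in
\eqref{1.10}.
\end{proof}

\section{Some Closing Remarks} \label{s6}

There is a sharp bound for curves that fail to close. Let $\vartheta$ be as in
\eqref{2.1}, but suppose $d=\abs{\int_\bbT T\, ds}>0$. Then, on $L^2(\bbT)$,
\begin{equation} \label{6.1}
-\frac{d^2}{ds^2}+\kappa^2\geq\biggl(\frac{2\pi}{2\pi+d}\biggr)^2.
\end{equation}
To see this, insert a straight segment of length $d$ at a point where $T$ is
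opposite in direction to $\int_\bbT T\, ds$. The result is a closed curve of
length $2\pi+d$. Extending a trial function by a constant on the segment leaves
its energy unchanged and does not decrease its norm, so \eqref{6.1} follows
from Theorem~\ref{T1.1} by scaling. Giving the segments in Example~\ref{E1.5}
the lengths $\pi(1-r)\pm d/2$ and taking $r\downarrow 0$ shows that the
constant is optimal for each $d<2\pi$. As $d\uparrow 2\pi$, it decreases to
$\frac14$, the threshold reached in \cite{EHL}.

Finally, Section~\ref{s5} relies on the Hopf map, which is special to two
functions. We do not know whether \eqref{1.10} holds with the same constant, at
each fixed $\alpha$, for sums of three or more Floquet eigenvalues.

\end{document}
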